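# Serre's problem and the Loughran–Rome–Sofos conjecture for hyperplane arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured asymptotic formula in Serre's problem on specialisations of Brauer classes on projective space, for every finite group of classes ramified along rational hyperplanes. The classes may be transcendental. The dimension and the number and position of the hyperplanes are arbitrary. More generally, we prove the Loughran–Rome–Sofos conjecture for fibrations of Kummer type along a hyperplane arrangement.

## 1. Introduction

Serre [Se] gave an upper bound for the number of rational points of bounded height at which a Brauer class of order 2 vanishes, and asked whether it is sharp. Loughran and Smeets [LS] extended the bound and the question to everywhere locally soluble fibres of general fibrations. Loughran, Rome and Sofos [LRS] conjectured an asymptotic formula. The closest previous results are of three kinds.

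* **Monomial coefficients.** After work of Hooley, Guo and Friedlander–Iwaniec, asymptotics are known for diagonal conics [LRS], Fermat curves [KPSS], and systems of conics with monomial coefficients [CKR]. Wilson [Wi] treats such a family over $\mathbb P^1\times\mathbb P^1$, and [MSSW] treats certain families over toric bases. The character sum method behind these results needs the equations of the ramification divisors to be independent variables.
* **Constant residues.** For arbitrary arrangements, Loughran and Matthiesen [LM] obtain the order of magnitude for *algebraic* Brauer classes, for multinorm equations, and for fibrations over $\mathbb P^1$. There the local conditions are multiplicative functions of linear forms.
* **Many variables.** Sofos [So] solves Serre's problem for symbols built from a nonsingular system of polynomials in sufficiently many variables. Gamburd, Ghosh, Sarnak and Whang [GGSW] treat the family of all ternary quadratic forms.

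We allow arbitrary linear relations among the hyperplanes together with non-constant residues.

Let $L_1,\dots,L_r$ be pairwise non-proportional primitive integral linear forms in $N\ge2$ variables. Put
$$D_i=\{L_i=0\},\qquad D_i^\circ=D_i\setminus\bigcup_{j\ne i}D_j,\qquad U=\mathbb P^{N-1}_{\mathbb Q}\setminus\bigcup_i D_i.$$
Write $\partial_i$ for the residue along $D_i$ and $\operatorname{ht}$ for the naive height.

**Theorem 1.** *Let $\mathscr B\subset\operatorname{Br}U$ be a finite subgroup whose elements all vanish at some common point of $U(\mathbb Q)$. Put $\delta_i=1/|\partial_i\mathscr B|$ and $\Delta=\sum_i(1-\delta_i)$. Then*
$$\#\{x\in U(\mathbb Q):\operatorname{ht}(x)\le B,\ b(x)=0\text{ for all }b\in\mathscr B\}\sim\frac{cB^N}{(\log B)^\Delta},\qquad c>0.$$

Now let $\pi:Y\to\mathbb P^{N-1}$ be a dominant morphism from a smooth projective $\mathbb Q$-variety, with geometrically integral generic fibre. For a prime divisor $D$, consider the geometric components of multiplicity one in the fibre over its generic point. Let $\Omega_D\subset\operatorname{Gal}(\overline{\mathbb Q(D)}/\mathbb Q(D))$ be the set of elements fixing at least one of them, and let $\delta_D$ be its Haar measure. We say that $\pi$ is *of Kummer type* if:

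* $\delta_D=1$ for $D\notin\{D_1,\dots,D_r\}$;
* each $\Omega_{D_i}$ is the preimage of a non-empty subset of the Galois group of a finite étale Galois cover of $D_i^\circ$ with abelian geometric monodromy.

The constant field of the cover need not be abelian.

**Theorem 2.** *Suppose $\pi$ is of Kummer type and has a smooth, everywhere locally soluble fibre over a rational point. Put $\delta_i=\delta_{D_i}$ and $\Delta=\sum_i(1-\delta_i)$. Then the number of everywhere locally soluble fibres over rational points of height at most $B$ is asymptotic to $cB^N(\log B)^{-\Delta}$, with $c>0$.*

For example, Theorem 1 covers the conics $fy_0^2+gy_1^2=y_2^2$ whenever $f$ and $g$ are each a product of an even number of linear forms. Theorem 2 also allows higher power residue conditions, as for Fermat curves with such coefficients.

**The constant.** Let $\theta_v$ be the indicator of the local condition at the place $v$, regarded as a function of a vector $x$, with $\theta_p=0$ on imprimitive vectors. Let $\mathscr S\subset\operatorname{Br}U$ be the subordinate Brauer group. It consists of the $\beta$ with every $\partial_i\beta\in\partial_i\mathscr B$ in Theorem 1, and with every $\partial_i\beta$ trivial on $\Omega_{D_i}$ in Theorem 2. Put $e(t)=e^{2\pi it}$, $\beta_v(x)=e(\operatorname{inv}_v\beta(x))$, and
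$$c(\mathcal K)=\prod_i\Gamma(\delta_i)^{-1}\sum_{\beta\in\mathscr S/\operatorname{Br}\mathbb Q}\ \int_{\mathcal K}\beta_\infty\ \prod_p\Big(1-\frac1p\Big)^{-\Delta}\int_{\mathbb Z_p^N}\theta_p\beta_p.\tag{1}$$
Then $c=\frac12c(\mathcal K)$ for $\mathcal K=\{x\in[-1,1]^N:\theta_\infty(x)=1\}$. This is the constant predicted in [LRS], written as a sum of Euler products as in [CKR]. We do not treat non-linear ramification divisors, or monodromy that is not of Kummer type.

**Method.** The first new ingredient gives cancellation in residue symbols between divisors of arbitrarily many linear forms (Proposition 11). We extract a small prime $\lambda$ from an auxiliary linear form. Cauchy–Schwarz then removes every symbol except those with numerator $\lambda$, and these are multiplicative functions of small conductor.

The second ingredient handles these functions. Put $\nabla_hf(x)=f(x)\overline{f(x+h)}$, write $\nabla_{\mathbf h}$ for the iterated operator, and let
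$$U_k(f)=\sum_{n\in\mathbb Z}\sum_{\mathbf h\in\mathbb Z^k}\nabla_{\mathbf h}f(n).$$
This is the $2^k$-th power of the Gowers norm, and is non-negative for $k\ge1$.

**Theorem 3.** *For each $k\ge2$ there is $C$ with the following property. Let $0<\eta<1/2$, and let $D,E$ be integers with $\eta^{-C}\le D\le E^{1/C}$. Let $\alpha$ and $g$ be supported on $(D,2D]$ and $[1,E]$. Suppose $\alpha$, $g$ and their Dirichlet convolution $f=\alpha*g$ are 1-bounded. If $U_k(f)\ge\eta(DE)^{k+1}$, then the sum of $g$ over some arithmetic progression of difference at most $\eta^{-C}$ has modulus at least $\eta^CE$.*

Earlier uniformity results for multiplicative functions, such as [FH] and those used in [LM], rely on the Green–Tao–Ziegler inverse theorem. Our proof is elementary and has polynomial bounds. It is inspired by degree lowering [PP] and concatenation [TZ]. Inserting a small prime by a variance estimate goes back to Daboussi and Kátai.

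## 2. Proof of Theorem 3

Throughout, $\mathbb E$ denotes an average and $\mathcal C$ denotes complex conjugation.

**Lemma 4.** *Let $T$ be a finitely supported function on an abelian group. Let $b_1,\dots,b_s$ be 1-bounded, and let $H_j$ be a finite non-empty set of periods of $b_j$. If the finite set $Y$ contains $\operatorname{supp}T-H_1-\dots-H_s$, then*
$$\Big|\sum_xT(x)\prod_jb_j(x)\Big|^{2^s}\le|Y|^{2^s-1}\,\mathbb E_{\mathbf h}\sum_x\nabla_{\mathbf h}T(x),$$
*where $h_j$ is the difference of two independent uniform elements of $H_j$.*

*Proof.* The sum equals $\sum_{x\in Y}\mathbb E_{k_j\in H_j}(T\prod_jb_j)(x+k_1+\dots+k_s)$. The factor $b_j$ does not depend on $k_j$. Apply Cauchy–Schwarz $s$ times, duplicating $k_j$ to remove $b_j$, and then Hölder's inequality in $x$. ∎

In this section $X=DE$, and $Y\prec Z$ means $Y\le\eta^{-O_k(1)}Z$. We take $C$ so large that all such factors are smaller than $D$, and all factors $D^{O_k(1)}$ are smaller than $X^{1/4}$. Write $\hat F(\theta)=\sum F(n)e(-\theta n)$.

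Call $\theta\in\mathbb R/\mathbb Z$ *major* if it lies within $\prec1/X$ of a rational with denominator $\prec1$. If $F$ is 1-bounded and supported on $[1,2X]$, then $\hat F'\ll X^2$. So a major $\theta$ with $|\hat F(\theta)|\succ X$ can be rounded into a fixed set of $\prec1$ major frequencies. We may therefore pigeonhole such frequencies.

With $F_{a,d}(m)=F(a+dm)$, orthogonality gives
$$\sum_{d\theta=\xi}\hat F(\theta)e(\theta a)=d\,\widehat{F_{a,d}}(\xi),\qquad\sum_{d\theta=\xi}|\hat F(\theta)|^2=d^2\,\mathbb E_{a\bmod d}|\widehat{F_{a,d}}(\xi)|^2.\tag{2}$$
For any 1-bounded $f$ supported on $[1,2X]$, define
$$\Theta_f(\mathbf h,\xi)=X^{-2}\,\mathbb E_{D<d\le2D}\sum_{d\theta=\xi}|\widehat{\nabla_{d\mathbf h}f}(\theta)|^2.$$
This is $O(1)$ by (2), and it vanishes unless $\|\mathbf h\|_\infty\le2E$.

**Lemma 5.** *Let $0\le j\le k$. If $\sum_{\mathbf h\in\mathbb Z^j}\sup_\xi\Theta_f(\mathbf h,\xi)\succ E^j$, then $\sum_{\mathbf h\in\mathbb Z^j}|\widehat{\nabla_{\mathbf h}f}(\theta)|^2\succ X^{j+2}$ for some major $\theta$.*

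*Proof.* **Step 1.** Fix $\mathbf h,\xi$ with $\Theta_f(\mathbf h,\xi)\succ1$. We show that for $\succ D$ values of $d$ there is a major $\theta$ with $|\widehat{\nabla_{d\mathbf h}f}(\theta)|\succ X$. Put
$$\Psi_d(n)=X^{-1}\sum_{d\theta=\xi}\overline{\widehat{\nabla_{d\mathbf h}f}(\theta)}\,e(-\theta n).$$
Then $\Psi_d\ll1$ by (2), and
$$\sum_{1\le n\le 2X}\ \sum_{D<d\le2D}\Psi_d(n)\prod_{\omega\in\{0,1\}^j}\mathcal C^{|\omega|}f(n+d\,\omega\cdot\mathbf h)\succ XD.$$
As a function of $(n,d)$, the factor indexed by $\omega$ has the periods $t(-\omega\cdot\mathbf h,1)$ with $1\le t\le D$. Apply Lemma 4 with $s=2^j$. We obtain $\succ D^{s+1}$ tuples $(d,\mathbf t)\in\mathbb Z^{s+1}$ for which all $d_\sigma=d+\sigma\cdot\mathbf t$, $\sigma\in\{0,1\}^s$, lie in $(D,2D]$ and
$$\Big|\sum_{n\in I}\prod_\sigma\mathcal C^{|\sigma|}\Psi_{d_\sigma}(n+n_\sigma)\Big|\succ X.\tag{3}$$
The interval $I\subset[1,2X]$ and the shifts $n_\sigma$ depend on the tuple.

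For $K\le D$, only $O(D^{s+1}/K)$ tuples have some $|t_i|<D/K$, or $\gcd(d_\sigma,d_{\sigma'})>K$ for some $\sigma\ne\sigma'$. So we may assume that all $|t_i|\succ D$ and that all these gcds are $\prec1$.

Put $M=\prod_\sigma d_\sigma$. Expanding (3) gives $M$ geometric sums with bounded coefficients and frequencies $\vartheta=\sum_\sigma(-1)^{|\sigma|}\theta_\sigma$, where $d_\sigma\theta_\sigma=\xi$. These frequencies lie in one coset of $M^{-1}\mathbb Z/\mathbb Z$, and each occurs $M/\operatorname{lcm}(d_\sigma)\prec1$ times. Those with $\|\vartheta\|\ge1/(2M)$ contribute $O(M^2)$. Hence, for each tuple, some choice of $(\theta_\sigma)$ satisfies
$$|\widehat{\nabla_{d\mathbf h}f}(\theta_{\mathbf 0})|\succ X,\qquad\|\vartheta\|\prec1/X.$$
It remains to show that $\theta_{\mathbf 0}$ is major.

We have $M\vartheta=\Pi\xi$, where $\Pi(d,\mathbf t)=\sum_\sigma(-1)^{|\sigma|}M/d_\sigma$ is a fixed integer polynomial. The mean value theorem gives
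$$|\Pi/M|\asymp|t_1\cdots t_s|D^{-s-1}\succ1/D.$$
In particular $\Pi\ne0$. Using any one tuple, write $\xi=u/v+\zeta$ with $(u,v)=1$, $1\le v\le D^{O(1)}$ and $|\zeta|\le D^{O(1)}/X$.

For every tuple we now have $\theta_\sigma=\rho_\sigma+\zeta/d_\sigma$ with $d_\sigma\rho_\sigma=u/v$. The rational number $\sum(-1)^{|\sigma|}\rho_\sigma$ has denominator dividing $vM$ and lies within $D^{O(1)}/X$ of an integer. It is therefore an integer. This has three consequences.

* $|\zeta\Pi/M|\prec1/X$, so $|\zeta/d|\prec1/X$.
* The denominator of $\rho_{\mathbf 0}$ divides $v\gcd(d,M/d)\prec v$.
* $v$ divides $\Pi(d,\mathbf t)$, for each of our $\succ D^{s+1}$ tuples.

The last property forces $v\prec1$, for any fixed non-zero polynomial $\Pi$. Indeed, let $\Pi$ have degree $w$ and leading coefficient $\Pi'$ in its last variable. For $\succ D^s$ choices of the other variables, there are $w+1$ roots modulo $v$ in an interval of length $\prec1$. Lagrange interpolation gives $v\mid q\Pi'$ with $1\le q\prec1$. Pigeonhole $q$ and use induction on the number of variables, with $\Pi'$ and $v/(v,q)$. Thus $\theta_{\mathbf 0}$ is major.

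**Step 2.** By Step 1 and pigeonholing, a single major $\theta$ satisfies
$$\mathbb E_d\sum_{\mathbf h\in\mathbb Z^j}|\widehat{\nabla_{d\mathbf h}f}(\theta)|^2\succ E^jX^2.$$
This proves the case $j=0$. For $j\ge1$, use $\sum_{h,n}\nabla_{dh}F(n)=d^{-1}\sum_{d\theta'=0}|\hat F(\theta')|^2$. The left side equals
$$\sum_le(\theta l)\,\mathbb E_d\sum_{\mathbf h,n}\nabla_{d\mathbf h}\nabla_lf(n)\le\frac{X^2}D\sum_l\sum_{\mathbf h'\in\mathbb Z^{j-1}}\Theta_{\nabla_lf}(\mathbf h',0).$$
So the case $j-1$ applies to $\nabla_lf$ for $\succ X$ values of $l$. Pigeonhole the resulting major frequency and sum over $l$. ∎

*Proof of Theorem 3.* In $U_k(f)$, expand the unshifted factor as $\sum_{dm=n}\alpha(d)g(m)$. Split $\mathbf h$ into classes $\mathbf a\in[0,d)^k$ modulo $d$. For each $(d,\mathbf a)$ we get a Gowers inner product with $g$ at the vertex $\mathbf 0$ and $f_{\omega\cdot\mathbf a,d}$ at each other vertex $\omega$.

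Apply the Gowers–Cauchy–Schwarz inequality in the first $k-1$ directions and Hölder's inequality in the last. The $2^{k-1}$-th power of the inner product is then $O(E^{(k+1)(2^{k-1}-1)})$ times
$$\sum_lU_{k-1}\big(g\,\overline{f_{a_k,d}(\cdot+l)}\big)=\sum_{\mathbf h\in\mathbb Z^{k-2}}\int_0^1|\widehat{\nabla_{\mathbf h}g}(\xi)|^2\,|\widehat{\nabla_{\mathbf h}f_{a_k,d}}(\xi)|^2\,d\xi.$$
The average of this expression over $d$ and $a_k$ is therefore $\succ E^{k+1}$. The first factor in the integral is independent of $d$ and $a_k$, and has integral at most $E$. By (2), the hypothesis of Lemma 5 holds with $j=k-2$.

If $k\ge3$, we get
$$X^k\prec\sum_{\mathbf h\in\mathbb Z^{k-2}}|\widehat{\nabla_{\mathbf h}f}(\theta)|^2=\sum_le(\theta l)\,U_{k-2}(\nabla_lf)\le U_{k-1}(f),$$
and we conclude by induction on $k$. If $k=2$, then $|\hat f(\theta)|\succ X$ with $\theta$ major, so $|\hat g(d\theta)|\succ E$ for some $d$. Splitting into residue classes and summing by parts finishes the proof. ∎

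## 3. Reduction to a counting theorem

We may add hyperplanes, so assume $r\ge2$. A *pencil* $P$ is a two-dimensional space of linear forms containing at least two of the $L_i$. Write $i\in P$ if $L_i\in P$. In that case choose $M_{iP}$ among the other $L_j$ in $P$.

The ratios $M_{iP}/M_{iP'}$ generate the units on $D_i^\circ$ modulo constants, and $D_i^\circ$ has trivial geometric Picard group. By Kummer theory, a Galois étale cover of $D_i^\circ$ with abelian geometric monodromy is dominated by one of the following form. Adjoin a Galois number field $K\supset\mu_m$, with $m$ even, and the $m$-th roots of these ratios. Fix $K$ and $m$, and call the Galois group
$$G_i=A_i\rtimes\operatorname{Gal}(K/\mathbb Q).$$

If a large prime $p$ divides $L_i(x)$ and no other $L_j(x)$, we have a Frobenius class $\operatorname{Fr}_{x,p}$. For fixed $\beta\in\operatorname{Br}U$ and large $p$, the standard evaluation formula [Ha, Cor. 2.4.3], with a suitable sign convention for residues, gives
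$$\beta_p(x)=(\partial_i\beta)(\operatorname{Fr}_{x,p})^{v_p(L_i(x))}.\tag{4}$$
Also $\beta_p(x)=1$ if $p\nmid\prod_iL_i(x)$.

Let $\Omega_i\subset G_i$ be conjugation-invariant sets containing $1$, and put $\delta_i=|\Omega_i|/|G_i|$ and $\Delta=\sum_i(1-\delta_i)$. Let $\mathscr S$ consist of the $\beta\in\operatorname{Br}U$ for which each $\partial_i\beta$ is a character of $G_i$ trivial on $\Omega_i$.

Fix a closed cone $Z\subset\mathbb A^N_{\mathbb Q}$ of codimension at least two that contains all $\{L_i=L_j=0\}$ with $i\ne j$. Call $x$ *$p$-bad* if it lies on $Z$ modulo $p$, or if $p^2$ divides some $L_i(x)$.

**Theorem 6.** *Let $\theta_p:\mathbb Z_p^N\to\{0,1\}$ be $\mathbb Z_p^\times$-invariant and locally constant almost everywhere. Suppose that for large $p$ and $x$ not $p$-bad,*
$$\theta_p(x)=\begin{cases}1&\text{if }p\nmid\prod_iL_i(x),\\ 1_{\Omega_i}(\operatorname{Fr}_{x,p})&\text{if }p\mid L_i(x).\end{cases}$$
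*Then for every bounded Jordan measurable $\mathcal K\subset\mathbb R^N$,*
$$\sum_{x\in B\mathcal K\cap\mathbb Z^N}\prod_p\theta_p(x)=(c(\mathcal K)+o(1))\,B^N(\log B)^{-\Delta}.$$

### Characters

For large $p$, let $\Xi_{i,p}$ be the group of tuples $(\xi_P)_{P\ni i}$ of characters of $\mathbb F_p^\times$ with $\xi_P^m=1$ and $\prod_P\xi_P=1$.

Our cover is pulled back from a split torus. The Frobenius class of an $\mathbb F_p$-point of this torus depends only on the point modulo $m$-th powers. For a uniformly random point, it is the class of a uniformly random element in a coset of $A_i$ above $\operatorname{Fr}_p\in\operatorname{Gal}(K/\mathbb Q)$. Fourier expansion on the torus gives
$$1_{\Omega_i}(\operatorname{Fr}_{x,p})=\sum_{\xi\in\Xi_{i,p}}c_{i,p}(\xi)\prod_{P\ni i}\xi_P(M_{iP}(x)),\qquad|c_{i,p}(\xi)|\le1.\tag{5}$$

Let $\epsilon=(\epsilon_P)_{P\ni i}$ have entries in $\{0,1\}$ and even sum. Let $\psi_\epsilon$ be the character of $G_i$ defined by the square root of $\prod_PM_{iP}^{\epsilon_P}$. Complex conjugation inverts $A_i$. So every linear character of $G_i$ is uniquely $\chi\psi_\epsilon$, where $\chi$ is a Dirichlet character factoring through $K$. Put
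$$c_i(\psi)=|G_i|^{-1}\sum_{g\in\Omega_i}\overline{\psi(g)}.$$
Then $c_i(\psi)=\delta_i$ if $\psi$ is trivial on $\Omega_i$, and $|c_i(\psi)|<\delta_i$ otherwise.

Let $\phi_{i,\epsilon}(p)$ be the coefficient in (5) of the tuple $\xi_P=(\frac\cdot p)^{\epsilon_P}$. It is the mean of $1_{\Omega_i}\psi_\epsilon$ over the coset above $\operatorname{Fr}_p$. It is therefore a class function on $\operatorname{Gal}(K/\mathbb Q)$, and its inner product with $\chi$ is $c_i(\chi\psi_\epsilon)$.

Call a tuple $(\psi_i)=(\chi_i\psi_{\epsilon_i})$, or the tuple $(\epsilon_i)$, *balanced* if $\sum_{i\in P}\epsilon_{i,P}$ is even for every pencil $P$.

**Lemma 7.** *The residues of $\beta\in\mathscr S$ form a balanced tuple and determine $\beta$ modulo $\operatorname{Br}\mathbb Q$. Conversely, for every balanced $(\psi_i)$ there are a Dirichlet character $\chi$ and a class $\beta\in\operatorname{Br}U$ with*
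$$\psi_1=\chi\,\partial_1\beta,\qquad\psi_i=\partial_i\beta\quad(i\ge2).$$
*One can take $\beta$ to be a sum of quaternion and cyclic symbols in the $L_i/L_1$. If $(\psi_i)$ is the tuple of residues of a class in $\operatorname{Br}U$, then $\chi=1$.*

*Proof.* Being balanced says that the second residues at each codimension-two stratum sum to zero. This holds for every Brauer class [BO]. The assertions about uniqueness and about $\chi=1$ follow from purity and $\operatorname{Br}\mathbb A^{N-1}=\operatorname{Br}\mathbb Q$.

Given a balanced tuple, pair off, within each $P$, the indices with $\epsilon_{i,P}=1$. This defines a graph in which all degrees are even. The sum of the quaternion symbols $(L_i/L_1,L_j/L_1)$ over its edges has residue $\pm\prod_{j\sim i}L_j$ along each $D_i$. This is $\psi_{\epsilon_i}$ up to a Dirichlet character. Add cyclic algebras $(\chi_i',L_i/L_1)$ to correct the residues for $i\ge2$. ∎

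Let $\beta\in\mathscr S$. By (4), $\theta_p\beta_p=\theta_p$ off the $p$-bad set, which has measure $O(p^{-2})$. By Weil's bound, the non-trivial terms of (5) have mean $O(p^{-1/2})$ on $D_i^\circ(\mathbb F_p)$. Hence
$$\int\theta_p\beta_p=1-\frac1p\sum_i(1-\phi_{i,0}(p))+O(p^{-3/2}).\tag{6}$$
Since $\phi_{i,0}$ has mean $\delta_i$, the products in (1) converge by Chebotarev's theorem.

### Deduction of Theorems 1 and 2

For Theorem 1, the residues in $\partial_i\mathscr B$ define an abelian étale cover of $D_i^\circ$. Take $\Omega_i$ to be their common kernel. Formula (4) verifies the hypothesis of Theorem 6. A class in $\operatorname{Br}\mathbb Q$ vanishes if and only if it vanishes everywhere locally.

For Theorem 2, take $\Omega_i$ to be the image of $\Omega_{D_i}$. Local solubility is locally constant where $\pi$ is smooth. Spread out $\pi$, and take $Z$ and $p$ large. If $x$ is not $p$-bad, the fibre modulo $p$ is split unless $p\mid L_i(x)$ and $\operatorname{Fr}_{x,p}\notin\Omega_i$ for some $i$. In the split case, Lang–Weil and Hensel's lemma give a $\mathbb Q_p$-point. In the other case $x$ meets $D_i$ transversally at a point with non-split fibre, so there is no $\mathbb Q_p$-point [LS, Thm. 2.8]. Thus Theorem 6 applies.

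It remains to prove $c>0$. Let $x_0$ be the given rational point. Every $\beta\in\mathscr S$ is defined at $x_0$, since $\delta_i=1$ if $x_0\in D_i$. Fix representatives of $\mathscr S/\operatorname{Br}\mathbb Q$ and a large $y$. Shrink $\mathcal K$ and the supports of the $\theta_p$, $p\le y$, to small cones about $x_0$ on which every $\beta_v$ is constant. For $p>y$, set $\theta_p=0$ on the $p$-bad set. This can only reduce the count. By reciprocity at $x_0$, all terms of (1) are now equal, and they are positive. ∎

### Simplifying the local conditions

The count in Theorem 6 is monotone in $\mathcal K$ and in each $\theta_p$. Setting $\theta_p$ equal to $0$, or to $1$, on the $p$-bad sets for all $p>y$ changes (1) by $O(1/y)$. The remaining $\theta_p$ can be approximated from above and below by periodic $\mathbb Z_p^\times$-invariant indicators. Likewise $\mathcal K$ can be approximated by finite unions of cubes, which we cut along the hyperplanes.

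We may therefore assume that **$\mathcal K$ is convex, no $L_i$ vanishes on it, and each $\theta_p$ has period $p^{O(1)}$.**

## 4. Small primes

Put
$$\mathcal L=\log B,\qquad z=\exp(\mathcal L^{1/4}),\qquad Q=\exp(\mathcal L^{1/2}),\qquad V=\prod_{p\le Q}(1-1/p).$$
A positive integer is *rough* if it has no prime factor $\le Q$. For $n\ne0$, let $n^\flat$ be its largest rough divisor. Let $\mathfrak a(n)$ be the indicator that $n$ has a prime factor in $(z,Q]$. Rankin's trick gives, for every $A$,
$$\#\{1\le n\le X:n/n^\flat>\exp(\mathcal L^{2/3})\}\ll_AX\mathcal L^{-A}.\tag{7}$$

A sum in $N'$ variables is *negligible* if it is $O_A(B^{N'}\mathcal L^{-A})$ for every $A$. By Cauchy–Schwarz, a negligible set remains negligible when weighted by powers of divisor functions of linear forms.

Let $\ell_1,\dots,\ell_t$, with $2\le t\ll1$, be pairwise non-proportional primitive linear forms with coefficients at most $\mathcal L^{O(1)}$. A *local weight* for these forms is a function
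$$w(x)=1_{\mathcal R}(x)\prod_{p\le Q}w_p(x).$$
Here $\mathcal R\subset\{\|x\|\le B\mathcal L^{O(1)}\}$ is convex and $w_p$ is a 1-bounded function on $\mathbb Z_p^{N'}$. We require the following, for some $1\le C\ll1$ and some positive integer $q\le\mathcal L^{O(1)}$, with $F=q\ell_1\cdots\ell_t$.

* **(W1)** $w_p(x')=w_p(x)$ whenever $x'\equiv x\pmod{(pF(x))^C\mathbb Z_p}$.
* **(W2)** If $p\nmid q$, then off a set of measure $O(p^{-2})$, $w_p$ agrees with a 1-bounded function $\tilde w_p$ of $x\bmod p$ that equals $1$ where $p\nmid F(x)$.

**Lemma 8.** *Up to a negligible error, $\sum_xw(x)=\operatorname{vol}(\mathcal R)\prod_{p\le Q}\int w_p$.*

*Proof.* Choose powers $p^{e_p}\in(Q^2,Q^3]$, and set $w_p=0$ where $p^{e_p}$ divides some $\ell_j$. This changes both sides negligibly. By (W1), $w_p$ now has period $Q^{O(1)}$. Put $u_p=w_p-1$. Then $\sum_p\int|u_p|\ll\log\mathcal L$.

Since $|w_p|\le1$, the expansion of $\prod(1+u_p)$ truncated to fewer than $J$ factors has error at most $\sum_{|S|=J}\prod_{p\in S}|u_p|$. To see this, group the omitted terms by their $J$ largest primes. Take $J=\lceil(\log\mathcal L)^2\rceil$. The truncation and its majorant have $B^{o(1)}$ terms, each of period $B^{o(1)}$, so they can be summed by counting lattice points. The majorant has mean $(O(\log\mathcal L))^J/J!\ll_A\mathcal L^{-A}$. ∎

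Call a bounded function $h$ supported on rough integers *SW* if, for every $A$,
$$\sum_{n\le X}h(n)\overline{\chi(n)}\ll_AX\mathcal L^{-A}$$
for all $B^{1/2}\le X\le B^2$ and all Dirichlet characters $\chi$ of modulus at most $\mathcal L^A$.

**Proposition 9.** *Let $w$ be a local weight in $N$ variables. Let $f_2,\dots,f_t$ be bounded, and let $f_1(n)=\mathfrak a(n)h(n^\flat)$ with $h$ SW. Then $\sum_xw(x)\prod_jf_j(\ell_j(x))$ is negligible.*

*Proof.* Enlarge $q$ so that the $\ell_j$ are pairwise independent modulo every $p\nmid q$. For such $p$, let $a_{p,j}$ be the mean of $\tilde w_p$ on the hyperplane $\ell_j=0$ modulo $p$, and put
$$w_p^0(x)=\prod_{j:\,p\mid\ell_j(x)}a_{p,j}.$$
For $p\mid q$ put $w_p^0=w_p$. With $u_p=w_p-w_p^0$ we have
$$w=\sum_dw^{(d)},\qquad w^{(d)}=1_{\mathcal R}\prod_{p\mid d}u_p\prod_{p\le Q,\ p\nmid d}w_p^0,$$
where $d$ is squarefree, $Q$-smooth and coprime to $q$. Let $R$ be a large power of $\mathcal L$.

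**Terms with $d>R$.** Put $T=w-\sum_{d\le R}w^{(d)}$. Choose a basis of height $\mathcal L^{O(1)}$ for each lattice $\ker\ell_j$. Apply Lemma 4, with $H_j$ the set of combinations of this basis with integer coefficients in $[1,B]$.

Regard $\nabla_{\mathbf h}T(x)$ as a function of $x$ and these coefficients. It is a linear combination of local weights with a common convex set and total coefficient mass $\mathcal L^{O(1)}$. By Lemma 8 we may replace its sum by the volume times its integral over $\prod_{p\le Q}\mathbb Z_p^{N'}$. Expanding again, this integral is
$$\sum_{(d_\omega),\ d_\omega>R}\ \prod_{p\le Q}\int\prod_{\omega:\,p\mid d_\omega}\mathcal C^{|\omega|}u_p(x_\omega)\prod_{\omega:\,p\nmid d_\omega}\mathcal C^{|\omega|}w_p^0(x_\omega),\tag{8}$$
where $\omega\in\{0,1\}^t$ and $x_\omega=x+\sum_j\omega_jh_j$.

If $p$ divides no $d_\omega$, its factor has modulus at most $1$. Otherwise we claim that its factor is $O(p^{-2})$. The forms $\ell_j(x_\omega)$ are pairwise independent modulo $p$, except that $\ell_j(x_\omega)$ does not depend on $\omega_j$. So, at a cost of $O(p^{-2})$, we may replace $w_p$ by $\tilde w_p$ and assume that at most one of these distinct forms vanishes modulo $p$.

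If none vanishes, the integrand is zero. If $\ell_j(x_\omega)$ vanishes, the integrand is either zero or a product over $x_\omega$ and its neighbour in direction $j$, with at least one factor $u_p$. Conditional on $p\mid\ell_j(x_\omega)$, these two points are independent and uniform on the hyperplane modulo $p$. On that hyperplane $\tilde w_p-a_{p,j}$ has mean zero. This proves the claim.

Grouping by $d=\operatorname{lcm}(d_\omega)$, we bound (8) by $\sum_{d>R}\tau(d)^{O(1)}d^{-2}\ll R^{-1/2}$. Thus $T$ contributes
$$\ll B^N\mathcal L^{O(1)}R^{-1/2^{t+1}},$$
where the exponent $O(1)$ is independent of $R$.

**Terms with $d\le R$.** The part of some $\ell_j(x)$ composed of primes dividing $qd$ exceeds $y$ for a proportion $O(qd\,y^{-1/2})$ of the ambient cube. Take $y$ to be a large power of $\mathcal L$. By (W1), the remaining $x$ fall into $\mathcal L^{O(1)}$ residue classes of modulus $\mathcal L^{O(1)}$, on each of which the factors at $p\mid qd$ are constant. Absorb the other $w_p^0$ into the $f_j$, and approximate $\mathcal R$ by $\mathcal L^{O(1)}$ cubes.

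It now suffices to show that $\sum\prod_jf_j'(\ell_j(x))$ is negligible when taken over a product of arithmetic progressions. Here the $f_j'$ are bounded and $f_1'(n)=(\alpha*h)(|n|)$. The function $\alpha$ is 1-bounded and, because of $\mathfrak a$, is supported on $Q$-smooth integers exceeding $z$.

Let $X=B\mathcal L^{O(1)}$ bound $\|x\|$ and all $|\ell_j(x)|$. Split according to the sign of $\ell_1(x)$, and split $\alpha$ into dyadic ranges $(D,2D]$. By (7), only $z/2\le D\le\exp(\mathcal L^{2/3})$ matters. In each piece truncate $h$ to $[1,\lceil X/D\rceil]$. The resulting convolution $f$ is bounded, because the factorisation into smooth and rough parts is unique. Theorem 3 and the SW property give $U_t(f)\ll_AX^{t+1}\mathcal L^{-A}$.

Finally, work modulo a sufficiently large prime $X'\asymp X$. The indicator of the product of progressions is a combination of additive characters of total mass $O(\mathcal L^N)$. For $j\ge2$ choose $v_j$ with $\ell_j(v_j)=0\ne\ell_1(v_j)$ modulo $X'$. Apply Lemma 4 to an additive character times $f\circ\ell_1$, along the $t$ subgroups generated by $v_2,v_2,v_3,\dots,v_t$. The additive character disappears, and the bound is $O\big(X^N(U_t(f)/X^{t+1})^{1/2^t}\big)$. This is negligible. ∎

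### Two families of SW functions

For a 1-bounded function $\phi$ on primes, put $h_\phi(n)=\prod_{p\mid n}\phi(p)$ for rough $n>1$, and $h_\phi(n)=0$ otherwise. For $|c|\le1$ define, using additive convolution,
$$W_c=\sum_{j\ge1}\frac{c^j}{j!}\kappa^{*j},\qquad\kappa(t)=\frac{1_{t>\log Q}}t.$$
Then $|W_c|\le W_{|c|}$, and
$$tW_c(t)=c\Big(1+\int_0^{t-\log Q}W_c\Big)\qquad(t>\log Q).\tag{9}$$
Hence $|W_c|\le1/\log Q\ll V$, and $W_c$ is Lipschitz for $t>\log Q$.

Let $c>0$, and rescale $t$ by $\log Q$. The Laplace transform of $W_c$ becomes $\exp(c\int_1^\infty e^{-su}du/u)-1$, which is asymptotic to $(e^\gamma s)^{-c}$ as $s\to0$. Karamata's Tauberian theorem, (9) and Mertens' theorem give
$$V^{-1}W_c(t)\sim(V\mathcal L)^{c-1}/\Gamma(c)\qquad(t\sim\mathcal L,\ c>0\text{ fixed}).\tag{10}$$

We use the Siegel–Walfisz theorem for Hecke characters [Go]. It states that, in a fixed number field, a non-trivial finite-order Hecke character whose conductor has norm at most $(\log u)^A$ has sum $O_A(u(\log u)^{-A})$ over the prime ideals of norm at most $u$.

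**Lemma 10.** *(a) For rough $n$ put*
$$h^\sharp_{i,\epsilon}(n)=V^{-1}\sum_\chi\chi(n)\,W_{c_i(\chi\psi_\epsilon)}(\log n),$$
*where $\chi$ runs over the linear characters of $\operatorname{Gal}(K/\mathbb Q)$. Then $h_{\phi_{i,\epsilon}}-h^\sharp_{i,\epsilon}$ is SW.*

*(b) Let $\lambda_*\ne1$ be a positive rational number of height $\mathcal L^{O(1)}$, whose numerator and denominator are squarefree and coprime to $m$. For rough $n$, choose independent uniform characters $\xi_p$ of $\mathbb F_p^\times$ with $\xi_p^m=1$, one for each $p\mid n$. Call the choice mixed unless all are trivial or all are Legendre symbols. Then $h(n)=\mathbb E\big[1_{\rm mixed}\prod_{p\mid n}\xi_p(\lambda_*)\big]$ is SW.*

*Proof.* Suppose that $\sum_{p\le u}\phi(p)\overline{\chi(p)}=c\operatorname{Li}(u)+O_A(u\mathcal L^{-A})$ for $u\ge Q$ and every $A$. We then call $c$ the mean of $\phi\bar\chi$. We claim that for $X\le B^2$,
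$$\sum_{n\le X}h_\phi(n)\overline{\chi(n)}=\int_1^XW_c(\log u)\,du+O_A(X\mathcal L^{-A}).\tag{11}$$
Up to $O(X/Q)$, the left side is $\sum_{j\ge1}\frac1{j!}\sum_{p_1\cdots p_j\le X}\prod_l(\phi\bar\chi)(p_l)$, with all $p_l>Q$. Replace the prime sums, one at a time, by integrals against $c\,du/\log u$. Each replacement costs $O(X\mathcal L^{-A}(\log\mathcal L)^{j-1})$. Summing over $j$ loses only a factor $\mathcal L$, which proves (11).

(a) By Artin induction and Siegel–Walfisz, $\phi_{i,\epsilon}\bar\chi$ has mean $c_i(\chi\psi_\epsilon)$ if $\chi$ factors through $K$, and mean $0$ otherwise. By the fundamental lemma of the sieve, the rough integers up to $u\ge B^{1/4}$ have density $V$ and are equidistributed in reduced classes to moduli $\mathcal L^{O(1)}$, with error $O_A(u\mathcal L^{-A})$. So, by partial summation, $h^\sharp_{i,\epsilon}$ satisfies (11) with the same main term.

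(b) We have $h=h_\phi-h_{\phi_0}-h_{\phi_1}$, where
$$\phi_0(p)=\frac1{\gcd(m,p-1)},\qquad\phi_1(p)=\phi_0(p)\Big(\frac{\lambda_*}p\Big),$$
$$\phi(p)=\phi_0(p)+\phi_1(p)+\phi_0(p)\sum_{l\mid m,\ l\ge3}\ \sum_{N\mathfrak p=p}\Big(\frac{\lambda_*}{\mathfrak p}\Big)_l,$$
and $\mathfrak p$ runs over primes of $\mathbb Q(\mu_l)$. The function $\phi_0$ is a combination of Dirichlet characters modulo $m$.

For $l\ge3$, the field $\mathbb Q(\mu_l,\lambda_*^{1/l})$ is not abelian over $\mathbb Q$. So no twist of $(\lambda_*/\cdot)_l$ by a Dirichlet character is trivial. By Siegel–Walfisz, the mean of $\phi\bar\chi$ is therefore the sum of the means of $\phi_0\bar\chi$ and $\phi_1\bar\chi$. At least one of these two is zero, because $(\lambda_*/\cdot)$ is not a character modulo $m$. Since $W_0=0$, the main terms in (11) cancel. ∎

## 5. Oscillation of the residue symbols

From now on $w=1_{B\mathcal K}\prod_{p\le Q}\theta_p$. This is a local weight for the $L_i$.

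The large sieve modulo squares of primes, as used in [Se] and [LS], and the density (6) give
$$\sum_{x\in B\mathcal K}\prod_p\theta_p(x)\ll B^N\mathcal L^{-\Delta},\qquad\sum_xw(x)\ll B^NV^\Delta.\tag{12}$$
Imposing $\mathfrak a(L_i(x))=0$ removes a further proportion $\phi_{i,0}(p)/p+O(p^{-3/2})$ of the classes at each $p\in(z,Q]$. It therefore improves both bounds by a factor $(\log z/\log Q)^{\delta_i}=o(1)$. So it suffices to estimate
$$\mathcal N=\sum_{x\in B\mathcal K}\ \prod_i\mathfrak a(L_i(x))\prod_p\theta_p(x).$$

By the geometric sieve [Bh, Thm. 3.3] and a direct count of square divisors, only $O(B^N/Q)$ vectors are $p$-bad for some $p>Q$. By (7), those with some $L_i(x)^\flat=1$ are also negligible. We discard or restore these vectors freely.

We express (5) as an expectation. For every $i$, every integer $n\ne0$ and every prime $p\mid n^\flat$, choose $\xi^{i,n,p}\in\Xi_{i,p}$ uniformly and independently. Put
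$$\xi_{i,n,P}=\prod_{p\mid n^\flat}\xi^{i,n,p}_P,\qquad J_P(x)=\prod_{i\in P}\xi_{i,L_i(x),P}(M_{iP}(x)),$$
$$b_i(n)=\mathfrak a(n)\,\mu^2(n^\flat)\,1_{n^\flat>1}\prod_{p\mid n^\flat}|\Xi_{i,p}|\,c_{i,p}(\xi^{i,n,p}).$$
Extend these by zero where they are undefined. Then $|b_i|\le\tau^{O(1)}$, and $J_P(x)$ depends only on the values at $x$ of the forms in $P$. Up to a negligible error,
$$\mathcal N=\mathbb E\sum_xw(x)\prod_ib_i(L_i(x))\prod_PJ_P(x).\tag{13}$$

Say that $n$ is *$(i,P)$-pure of type $0$* if all $\xi_P^{i,n,p}$ are trivial, and *of type $1$* if all are Legendre symbols. Otherwise say that $n$ is *$(i,P)$-mixed*. Order the pairs $(i,P)$ with $i\in P$, and split (13) into finitely many cases.

* **Mixed cases:** a given pair $(i,P)$ is the first for which $L_i(x)$ is mixed.
* **Pure cases:** every $L_i(x)$ is $(i,P)$-pure of a given type $\epsilon_{i,P}$, for all $P\ni i$.

The indicator of each case is a product of functions of the $L_i(x)$. We absorb it into the $b_i$.

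**Proposition 11.** *Every mixed case and every unbalanced pure case makes a negligible contribution to (13).*

*Proof.* In a mixed case, relabel so that the distinguished pair is $(1,P)$. In an unbalanced pure case, choose $P$ such that $I=\{i\in P:\epsilon_{i,P}=1\}$ has odd size.

Let $S=\lceil\mathcal L^A\rceil$ and $H=S^C$, with $A$ and $C$ large integers. Below, the exponents in $S^{O(1)}$ do not depend on $A$ or $C$. The same holds for $\mathcal L^{O(1)}$ in Step 1.

**Step 1: inserting a prime.** Setting $b_i(n)=0$ when $\tau(n)>S$ costs $O(B^N\mathcal L^{O(1)}/S)$. So we may also assume $|b_i|\le S^{O(1)}$.

Fix integer vectors $v_1,\dots,v_s$, none annihilated by all of $P$, such that each $L_i$ and each pencil $P'\ne P$ annihilates at least one of them. Fix a basis $\Lambda_1,\Lambda_2$ of the integral forms in $P$, and an integer vector $v_0$ with $\Lambda_1(v_0)=1$ and $\Lambda_2(v_0)=0$.

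Let $\mathcal A$ consist of the forms $\Lambda_1+t\Lambda_2$, $1\le t\le S$, that vanish at no $v_j$ and are proportional to no $L_i$. Then $|\mathcal A|=S-O(1)$. Let $\mathcal P$ be the set of primes in $(H,2H]$, and put $\sigma=\sum_{\lambda\in\mathcal P}1/\lambda\gg1/\mathcal L$.

The congruence conditions $\lambda\mid\Lambda(x)$, for $(\Lambda,\lambda)\in\mathcal A\times\mathcal P$, are pairwise independent. Hence
$$\nu(x)=\frac{\#\{(\Lambda,\lambda):\lambda\mid\Lambda(x)\}}{\sigma|\mathcal A|}\quad\text{satisfies}\quad\sum_{x\in B\mathcal K}|\nu(x)-1|^2\ll\frac{B^N\mathcal L}S.$$
Inserting $\nu$ into (13) therefore costs $O(B^N\mathcal L^{O(1)}S^{-1/2})$.

Fix $\Lambda\in\mathcal A$ and discard the negligible set $\Lambda(x)=0$. Let $\Sigma$ be the random sum in (13), weighted by $\#\{\lambda\in\mathcal P:\lambda\mid\Lambda(x)\}$. It suffices to prove $\mathbb E|\Sigma|\ll B^N/S$.

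**Step 2: Cauchy–Schwarz.** Write $\Lambda(x)=a\lambda$, so that $0<|a|\ll SB/H$. For $i\in P$ we have $M_{iP}\equiv\gamma_i\Lambda$ modulo $L_i$, with $\gamma_i$ a non-zero rational number of height $S^{O(1)}$. Therefore
$$J_P(x)=\prod_{i\in P}\xi_{i,L_i(x),P}(\gamma_ia)\ \prod_{i\in P}\xi_{i,L_i(x),P}(\lambda).$$
For fixed $a$, the first product is a product of functions of the individual $L_i(x)$.

In the mixed case put
$$T(x,\lambda)=w(x)\,\mathfrak a(L_1(x))\,1_{L_1(x)\text{ is }(1,P)\text{-mixed}}\prod_{i\in P}\xi_{i,L_i(x),P}(\lambda),$$
and in the pure case put
$$T(x,\lambda)=w(x)\prod_{i\in I}\Big(\frac\lambda{L_i(x)^\flat}\Big).$$
Set $T(x,\lambda)=0$ for $\lambda\notin\mathcal P$. For fixed $a$, the summand of $\Sigma$ is $T(x,\Lambda(x)/a)$ times a product of functions of size $S^{O(1)}$, each invariant under translation by some $v_j$.

Apply Lemma 4 on the lattice $\{x:a\mid\Lambda(x)\}$, with $H_j=\{kav_j:1\le k\le H\}$ and $|Y|\ll(SB)^N/|a|$. Then apply Hölder's inequality in $a$. Parametrise the solutions of $\Lambda(x)=a\lambda$ by $x=y+a(\lambda-1)v_0$ with $a=\Lambda(y)$. This gives
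$$|\Sigma|^{2^s}\ll S^{O(1)}B^{N(2^s-1)}\,\mathbb E_{\mathbf h}\sum_{\lambda\in\mathcal P}\ \sum_{\substack{y\in\mathbb Z^N\\\Lambda(y)\ne0}}\ \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}T(g_\omega y,\lambda_\omega).\tag{14}$$
Here $h_j$ is the difference of two independent uniform integers in $[1,H]$, and
$$\lambda_\omega=\lambda+\sum_j\omega_jh_j\Lambda(v_j),\qquad g_\omega y=y+\Lambda(y)\Big((\lambda-1)v_0+\sum_j\omega_jh_jv_j\Big).$$
Only terms with all $\lambda_\omega\in\mathcal P$ occur. Since $\det g_\omega=\lambda_\omega$, the function $\prod_\omega w(g_\omega y)$ is a local weight for the primitive forms underlying the $L_i\circ g_\omega$.

In the mixed case, write $L_i=e_iL_1+e_i'\Lambda$ for $i\in P$. Then $e_i'\ne0$ for $i\ne1$, and
$$L_i(g_\omega y)=e_iL_1(g_{\mathbf 0}y)+\Big(e_i'\lambda+\sum_j\omega_jh_jL_i(v_j)\Big)\Lambda(y).\tag{15}$$
The bracket is a non-zero linear form in $(\lambda,\mathbf h)$, unless $i=1$ and $\omega$ is supported on $J=\{j\ge1:L_1(v_j)=0\}$.

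Call $(\lambda,\mathbf h)$ *degenerate* if two of the $\lambda_\omega$ coincide or, in the mixed case, if one of these non-zero brackets vanishes. The degenerate parameters lie on $O(1)$ hyperplanes, so they have total weight $O(1)$ in $\mathbb E_{\mathbf h}\sum_\lambda$. Each has inner sum $O(B^N/H)$.

We show below that the inner sum has negligible expectation for all non-degenerate parameters. Then (14) gives $\mathbb E|\Sigma|\ll S^{O(1)}H^{-1/2^s}B^N$, which suffices for large $C$. The condition $\Lambda(y)\ne0$ can be dropped at negligible cost.

**Step 3: the unbalanced pure case.** By Hilbert reciprocity,
$$\Big(\frac{\lambda_\omega}{n^\flat}\Big)=\prod_{p\le Q}(\lambda_\omega,n)_p.$$
So the whole summand in (14) is a local weight. Consider its local integral at $p=\lambda$. Replace $y$ by $uy$, where $u\in\mathbb Z_\lambda^\times$ is a non-square. The functions $\theta_\lambda(g_\omega y)$ are unchanged. The Hilbert symbols are multiplied by
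$$\prod_\omega(\lambda_\omega,u)_\lambda^{|I|}=-1,$$
because the primes $\lambda_\omega$ are distinct and $|I|$ is odd. So the local integral vanishes, and the sum is negligible by Lemma 8.

**Step 4: the mixed case.** Off $O(1)$ hyperplanes, distinct forms $L_i\circ g_\omega$ take distinct values at $y$. By independence, the expectation of the summand is then $\prod_\omega w(g_\omega y)$ times a product of 1-bounded functions of the forms $L_i\circ g_\omega$ with $i\in P$.

The forms $L_1\circ g_{\mathbf 0}$ and $\Lambda$ are independent. By (15), $L_i\circ g_\omega$ is therefore proportional to $L_1\circ g_{\mathbf 0}$ only when $i=1$ and $\omega$ is supported on $J$. In that case the two forms are equal. The function attached to this form is
$$n\longmapsto\mathfrak a(n)\,\mathbb E\big[1_{n\text{ is }(1,P)\text{-mixed}}\ \xi_{1,n,P}(\lambda_*)\big],\qquad\lambda_*=\prod_{\operatorname{supp}\omega\subset J}\lambda_\omega^{(-1)^{|\omega|}}.$$

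If $P$ is the only pencil containing $L_1$, no $n$ is mixed. Otherwise each $\xi_P^{1,n,p}$ is uniform among the characters of order dividing $m$. Since the primes $\lambda_\omega$ are distinct, Lemma 10(b) shows that our function is $\mathfrak a(n)h(n^\flat)$ with $h$ SW.

The content of $L_1\circ g_{\mathbf 0}$ is less than $z$, so dividing by it affects neither $\mathfrak a$ nor the rough part. Proposition 9 shows that the sum over $y$ is negligible. ∎

## 6. The main term

Only the balanced pure cases remain. Write $n_i=L_i(x)^\flat$. For a linear character $\psi_i$ of $G_i$, put $\psi_i[x]=\prod_{p\mid n_i}\psi_i(\operatorname{Fr}_{x,p})$. Taking expectations in (13), the case $(\epsilon_i)$ contributes, up to a negligible error,
$$\sum_xw(x)\prod_i\mathfrak a(L_i(x))\,h_{\phi_{i,\epsilon_i}}(n_i)\,\psi_{\epsilon_i}[x].\tag{16}$$

Let $\psi=(\psi_i)$ be balanced, and take $\beta,\chi$ from Lemma 7. Let $\chi_v$ be the local components of the idele class character attached to $\chi$, normalised by $\chi_p(p)=\chi(p)$ at unramified $p$. If $x$ is not $p$-bad for any $p>Q$, then (4) and global reciprocity give
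$$\prod_i\psi_i[x]=\varrho_\psi(x),\qquad\text{where }\ \varrho_\psi(x)=\prod_{v\le Q\text{ or }v=\infty}\overline{\beta_v(x)\chi_v(L_1(x))}.\tag{17}$$
The real factor is constant on $B\mathcal K$. Since $\beta$ is a sum of symbols in the $L_i/L_1$, the function $w\varrho_\psi$ is a constant multiple of a local weight.

By (17), Proposition 9 and Lemma 10(a), we may replace the functions $h_{\phi_{i,\epsilon_i}}$ in (16) by $h^\sharp_{i,\epsilon_i}$, one at a time. Expand these and apply (17) again. Up to a negligible error,
$$\mathcal N=\sum_{\psi\text{ balanced}}\ \sum_xw(x)\varrho_\psi(x)\prod_i\mathfrak a(L_i(x))\,V^{-1}W_{c_i(\psi_i)}(\log n_i).$$

By (7), $\log n_i\sim\mathcal L$ uniformly outside a negligible set. Recall that $|c_i(\psi_i)|<\delta_i$ unless $\psi_i$ is trivial on $\Omega_i$. Since $V\mathcal L\to\infty$, (10) gives
$$V^{-1}W_{c_i(\psi_i)}(\log n_i)=(V\mathcal L)^{\delta_i-1}\Big(\frac{1_{\psi_i|_{\Omega_i}=1}}{\Gamma(\delta_i)}+o(1)\Big).$$
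By (12), the $o(1)$ terms contribute $o(B^N\mathcal L^{-\Delta})$. By the remark after (12), the factors $\mathfrak a$ can now be removed at the same cost. Thus
$$\mathcal N=\frac{(V\mathcal L)^{-\Delta}}{\prod_i\Gamma(\delta_i)}\sum_{\substack{\psi\text{ balanced}\\\psi_i|_{\Omega_i}=1\text{ for all }i}}\ \sum_xw(x)\varrho_\psi(x)+o(B^N\mathcal L^{-\Delta}).$$

Evaluate the inner sum by Lemma 8. If $\chi\ne1$, then $\chi$ is ramified at some prime $p$. Both $\theta_p$ and $\beta_p$ are invariant under scaling by $\mathbb Z_p^\times$, so the local integral at $p$ vanishes.

By Lemma 7, the remaining tuples correspond bijectively to $\mathscr S/\operatorname{Br}\mathbb Q$. The inner sum for $\beta$ is, up to a negligible error,
$$B^N\int_{\mathcal K}\overline{\beta_\infty}\ \prod_{p\le Q}\int\theta_p\overline{\beta_p}.$$
Replace $\beta$ by $-\beta$, and recall that $V^{-\Delta}=\prod_{p\le Q}(1-1/p)^{-\Delta}$. We obtain $\mathcal N=(c(\mathcal K)+o(1))B^N\mathcal L^{-\Delta}$. This proves Theorem 6, and hence Theorems 1 and 2. ∎
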